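\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\hZ}{\widehat{\bf Z}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pf}{\noindent{\sl Proof:} }
\begin{document}

\centerline{\Large The Fox matrix and the finite quotients}
\smallskip
\centerline{\Large of a free-by-cyclic group}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract}

\medskip
The mapping torus of an irreducible atoroidal automorphism of a free group is
distinguished from every other free-by-cyclic group by its finite quotients. The
proof starts from the trace formula for the characteristic polynomial of the Fox
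matrix. It also shows that the finite quotients of $\Out(F_n)$ determine the
conjugacy class of such an automorphism.

\medskip
\noindent{\bf AMS Classification numbers}\quad Primary: 20E18, 20E36, 20F67.

\medskip
\noindent{\bf Keywords:} free-by-cyclic group, profinite rigidity, Fox matrix,
twisted Alexander polynomial, train track.

\section{Introduction}

A free-by-cyclic group is the mapping torus $G=F\rtimes_\varphi\Z$ of an
automorphism $\varphi$ of a finitely generated free group $F$. It is an open
problem whether two such groups with the same finite quotients, or equivalently
with isomorphic profinite completions, must be isomorphic. Bridson, Reid and
Wilton \cite{BRW} dealt with fibres of rank 2. In higher rank the best result
known to me is that of Hughes and Kudlinska \cite{HK}. They show that if $\varphi$
is irreducible and $b_1(G)=1$ then only finitely many irreducible free-by-cyclic
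groups share the completion $\wh G$. Their work follows Liu's finiteness theorem
for hyperbolic 3-manifolds \cite{Liu}. For 3-manifolds the questions left by Liu
are the subject of recent preprints of Hanany \cite{Hanany} and Xu \cite{Xu}, which
are not used here.

My aim is to settle the problem when $\varphi$ is irreducible and atoroidal, which
is the generic case in rank at least 3. This means that $\varphi$ permutes no
system of proper free factors up to conjugacy, and has no non-trivial periodic
conjugacy class. I show in theorem 3 that every isomorphism from $\wh G$ to the
completion of a free-by-cyclic group $G'$ carries $G$ to a conjugate of $G'$. There
is no restriction on $b_1(G)$ or on the monodromy of $G'$. It follows that any
element of $\Out(F)$ which is conjugate to $\varphi$ in all finite quotients is
conjugate to $\varphi$.

The starting point is Morton's calculation of Fiedler's invariant \cite{Morton}. He
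takes the logarithm of the characteristic polynomial of the Burau matrix, so that
its coefficients become traces, and reads these as signed counts of closed paths
sorted by winding number. The Burau matrix is a specialisation of the Fox matrix
of a braid automorphism. For a general $\varphi$ the same calculation, twisted by
finite representations, counts closed orbits sorted by conjugacy class. As in
\cite{Liu,HK}, this shows that an isomorphism which respects the fibres takes each
closed orbit to a conjugate of an element of $G'$.

Two further steps are needed. The conjugating element depends on the orbit, and in
section 4 I show that a single one will do. Here again a count of crossings is read
from a trace, in a representation depending on a parameter. In section 5 I use the
factors of the characteristic polynomial to show that every isomorphism respects
integral homology, which allows the fibres to be matched in a finite cover. I close
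with a remark on reducible automorphisms, for which the problem is not settled here.

\section{Fox matrices}

Write $G=\langle x_1,\ldots,x_n,t\mid x_it=t\varphi(x_i)\rangle$, and let
$\chi:G\to\Z$ be the degree, with $\chi(t)=1$ and kernel $F$. The kernel of its
extension $\wh G\to\hZ$ is $\wh F$. Let $J$ be the matrix over $\Z G$ with entries
$t\,\partial\varphi(x_i)/\partial x_j$. The Fox matrix of the presentation is
$I-J$, followed by one further column with entries $x_i-1$.

For each conjugacy class $\gamma$ of positive degree define an integer $r(\gamma)$
by
\[ t^N-\tr J^N=\sum_{\chi(\gamma)=N}r(\gamma)\,\gamma, \]
where each group element on the left is replaced by its conjugacy class. Call
$\gamma$, or any of its elements, {\sl essential} if $r(\gamma)\ne0$. There are
finitely many essential classes of each degree. If $f$ is a graph map representing
$\varphi$, with isolated periodic points, then $r(\gamma)$ is the sum of the
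indices of the fixed points of $f^N$ whose closed orbits in the mapping torus
represent $\gamma$. Two fixed points give the same class exactly when one is Nielsen
equivalent to an iterate of the other. See \cite{Jiang} for these facts.

Put $H=H_1(G)/{\rm torsion}$, write $[g]$ for the class of $g$ in $H$, and write
$z^h$ for the monomial corresponding to $h\in H$. Given a representation
$\rho:G\to GL(d,\ol\Q)$ with finite image, substitute $\rho(g)z^{[g]}$ for $g$ in
$I-J$ and in $1-t$, and call the determinants $D_\rho$ and $E_\rho$. Both have
constant term 1, and their other terms have positive degree. The formula
$\ln\det(I-B)=-\sum\tr(B^N)/N$ gives
\begin{equation}\label{log}
\ln D_\rho-\ln E_\rho=\sum_\gamma\frac{r(\gamma)}{\chi(\gamma)}\,
\tr\rho(\gamma)\,z^{[\gamma]}.
\end{equation}
The irreducible factors of $E_\rho$ have the form $z^{[t]}-\zeta$, with $\zeta$ a
root of unity.

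Let $V$ be a finite-dimensional right $G$-module over any field. Then $H_*(F;V)$ is
the homology of a complex $V^n\to V$, on whose two terms $t$ acts by $J$ and by
$t$. Hence
\begin{equation}\label{lef}
\sum_{\chi(\gamma)=N}r(\gamma)\tr(\gamma|V)=\tr(t^N|H_0(F;V))-\tr(t^N|H_1(F;V)).
\end{equation}

The group $G$ is torsion-free, and it is hyperbolic exactly when $\varphi$ is
atoroidal \cite{Brinkmann}. It is then virtually compact special
\cite{HagenWise,Agol}. I use the following properties of a torsion-free hyperbolic
virtually compact special group $\Gamma$. A bar denotes closure in $\wh\Gamma$.

\begin{itemize}
\item[(a)] A subgroup of finite index embeds convex cocompactly in a finitely
generated right-angled Coxeter group \cite{HW}.
\item[(b)] If $A$ and $B$ are quasiconvex subgroups then $A$ and $AB$ are separable
\cite{HW,Min1}, and $\ol A\cap\ol B=\ol{A\cap B}$ \cite{WZ,Min3}.
\item[(c)] $\Gamma$ is conjugacy separable, and the centraliser in $\wh\Gamma$ of
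an element of $\Gamma$ is the closure of its centraliser in $\Gamma$
\cite{MZ,Min2}.
\item[(d)] If $A$ is quasiconvex there is a bound on the number of distinct cosets
$gA$ which can be fixed by one non-trivial element \cite{GMRS}.
\end{itemize}

The group $\hZ/\Z$ is torsion-free. One consequence is that
\begin{equation}\label{root}
y\in\wh\Gamma,\quad 1\ne y^m\in\Gamma\quad\Longrightarrow\quad y\in\Gamma .
\end{equation}
Indeed the centraliser of $y^m$ in $\Gamma$ is a cyclic group $\langle c\rangle$,
with closure $\hZ$ by (b). By (c) we have $y=c^\lambda$ with $\lambda\in\hZ$, and
$m\lambda\in\Z$ forces $\lambda\in\Z$.

\section{Closed orbits}

Throughout, primes refer to a second free-by-cyclic group $G'$, and
$\Theta:\wh G\to\wh{G'}$ is an isomorphism. An element of a completion $\wh\Gamma$
is {\sl conjugate into} $\Gamma$ if it is conjugate in $\wh\Gamma$ to an element of
$\Gamma$. The first lemma is the argument of \cite{Liu,HK}.

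\begin{lemma} Suppose that $G$ is hyperbolic and that $\chi'\Theta=\chi$. Then
$\Theta(g)$ is conjugate into $G'$ for every essential $g\in G$.
\end{lemma}

\pf Use $\Theta$ to identify the finite quotients of $G$ and $G'$, and let $Q$ be
one of them. For a finite module $V$ the right side of (\ref{lef}) depends only on
$\wh G$ and $\chi$, since $H_i(F;V)=H_i(\wh F;V)$ for $i=0,1$, and all elements of
degree 1 act on it in the same way. Apply this to the reductions, modulo infinitely
many primes, of a representation of $Q$ over a number field. We find that every
character of $Q$ takes the same value on $\sum r(\gamma)\gamma$ as on
$\sum r'(\gamma')\gamma'$, the sums being over classes of degree $N=\chi(g)$. The
two sums therefore agree as combinations of conjugacy classes of $Q$.

By (c), every sufficiently large $Q$ separates the class of $g$ from the other
essential classes of degree $N$. In such a $Q$ it must coincide with an essential
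class of $G'$ of degree $N$. There are finitely many of these, so one of them
serves for all $Q$, and compactness gives a conjugating element in $\wh{G'}$.

\begin{lemma} If $\varphi$ is irreducible and atoroidal then $G$ is generated, as a
group, by a subsemigroup $S$ all of whose elements are essential.
\end{lemma}

\pf Take a train track representative $f$ which stretches every edge affinely by a
factor $\lambda>1$, \cite{BH}. It has finitely many indivisible periodic Nielsen
paths \cite{BFH}. Let $\Omega$ be the finite set made up of their endpoints and the
vertices. A fixed point $x\notin\Omega$ of $f^N$ is alone in its Nielsen class,
because any Nielsen path from $x$ would begin with an indivisible periodic one. The
same is then true of the iterates of $x$. They all have the same index $\pm1$, so
the closed orbit through $x$ is essential.

Form a directed graph $\Phi$ with a vertex for each edge $e$, and an arrow $e\to
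e'$ for each time that $f(e)$ crosses $e'$. It is strongly connected. Map it to the
mapping torus by sending each vertex to the midpoint of its edge. Each arrow is sent
to a flow segment starting in the corresponding subinterval of $e$, joined to the
midpoints within $e$ and $e'$.

I claim that $\pi_1(\Phi)$ maps onto $G$, or equivalently that the pull-back of
$\Phi$ to the universal cover of the mapping torus is connected. This cover
contains a tree at each integer level, and the flow maps each tree to the next by a
lift $\tilde f$. The vertices of the pull-back are the edges of these trees, and all
edges of $\tilde f^k(\tilde e)$ lie in the same component as $\tilde e$. Call a turn
{\sl taken} if some $f^k(e)$ crosses it. Since $\varphi$ is onto, every lift of a
taken turn is crossed by some $\tilde f^k(\tilde e)$, so its two edges lie in one
component. Now $\varphi$ is fully irreducible \cite{DKL}, and so the taken turns
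connect all the edge-ends at each vertex \cite{Kapovich}. Each tree thus lies in
one component. Consecutive trees are joined by arrows, and the claim follows.

Fix an edge $e$. By strong connectivity the closed directed paths at $e$ generate
$\pi_1(\Phi)$. Such a path $w$, of length $N$, determines a subinterval $I_w$ of
$e$ which $f^N$ maps onto $e$. This contains a fixed point of $f^N$ whose orbit is
freely homotopic to $w$. For given $N$ these intervals have disjoint interiors, and
their number is unbounded as $N$ grows. We can therefore choose $w_0$ with
$I_{w_0}\cap\Omega=\emptyset$. Let $S$ be the image in $G$ of the closed directed
paths which begin with $w_0$. It is a semigroup of essential elements, and it
generates $G$ because it contains $w_0$ and every $w_0w$.

\section{Simultaneous conjugacy}

\begin{theorem} Let $\Gamma$ be a torsion-free hyperbolic virtually compact special
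group, and let $s_1,\ldots,s_k\in\wh\Gamma$. Suppose that every positive word in
the $s_i$ is conjugate into $\Gamma$. Then there is one element $x\in\wh\Gamma$
with $x^{-1}s_ix\in\Gamma$ for all $i$.
\end{theorem}

\pf We may assume that all $s_i\ne1$ and that $s=s_1$ lies in $\Gamma$. We are free
to replace $\Gamma$ by a normal subgroup $U$ of finite index, and the $s_i$ by
powers lying in $\ol U$. The hypothesis is inherited because $\wh\Gamma=\ol
U\,\Gamma$, and the conclusion passes back by (\ref{root}). So by (a) we may assume
that $\Gamma$ is convex cocompact in a right-angled Coxeter group $W$.

For a generator $v$ of $W$, let $W_0$ be generated by the other generators, and
$W_1$ by those among them which commute with $v$. Then
\[ W=W_0*_{W_1}(W_1\times\langle v\rangle). \]
Write $\ell$ for translation length on the Bass--Serre tree. The edges of this tree
record the walls of type $v$ in the Davis complex, on which $W$ acts properly. We
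can therefore choose $v$ with $\ell(s)>0$. Let $T$ be the minimal
$\Gamma$-invariant subtree, so that $T/\Gamma$ is finite. The stabiliser $C_e$ in
$\Gamma$ of an edge $e$ is an intersection of two convex cocompact subgroups of
$W$, and so is quasiconvex in $\Gamma$. If $g=x\gamma x^{-1}$, with
$\gamma\in\Gamma$ and $x\in\wh\Gamma$, put $\ell(g)=\ell(\gamma)$. This is well
defined by (c).

\medskip
\noindent{\sl A bound from traces.} Suppose that $a$, $b$ and all the elements
$a^mb^m$ are conjugate into $\Gamma$. I claim that there is a constant $C$ with
\begin{equation}\label{bound}
\ell(a^mb^m)\le m\ell(a)+m\ell(b)+C\qquad\hbox{for all }m\ge1.
\end{equation}

Take a basis vector $e_i$ for each generator $i$ of $W$, and let $i$ act by
$y\mapsto y-\alpha_i(y)e_i$. Here $\alpha_i(e_i)=2$, while $\alpha_i(e_j)=0$ for
distinct commuting generators. For the remaining pairs put $\alpha_i(e_j)=-2$ if
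$i\ne v$, and $\alpha_v(e_j)=-q$. This defines a representation $\sigma$ of $W$
over $\Z[q]$, which agrees on $W_0$ with the Tits representation. We have
\[ \sigma(v)=\sigma_0+q\,e_v\beta, \]
where $\sigma_0$ is constant and $\beta$ is the sum of the coordinates belonging to
generators which do not commute with $v$.

An element with $\ell>0$ is conjugate to $vw_1\cdots vw_l$, where $w_j\in
W_0\setminus W_1$ and $\ell=2l$. The entries of its matrix have degree at most $l$,
and the coefficient of $q^l$ in its trace is $\prod\beta(w_je_v)$. Each $w_je_v$ is
a positive root, as its $e_v$-coordinate is 1. If $\beta(w_je_v)$ were zero this
root would be supported on the generators of $W_1\times\langle v\rangle$. It would
then be a root of that group, and so equal to $e_v$. But $w_j$ does not commute with
$v$. Hence the trace has degree exactly $l$.

Give $\Q(q)$ the non-archimedean absolute value $|P|=\exp(2\deg P)$. The
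calculation shows that $\sigma(\gamma)$ has spectral radius $\exp\ell(\gamma)$. This
holds also when $\ell(\gamma)=0$, since $\gamma^2$ is then conjugate into $W_0$.

Now identify $q$ with a transcendental element of $\Z_p$, for some prime $p$. The
representation takes values in a profinite matrix group, and so extends to
$\wh\Gamma$. Extend $|\cdot|$ to the algebraic closure of $\Q_p$, regarded just as
a field. Conjugate matrices have the same eigenvalues, so $\sigma(g)$ has spectral
radius $\exp\ell(g)$ whenever $g$ is conjugate into $\Gamma$. By the
Cayley--Hamilton theorem and the ultrametric inequality, the entries of
$\sigma(a)^m$ are bounded by a constant times $\exp m\ell(a)$, and likewise for
$b$. Multiplying the two bounds gives (\ref{bound}).

\medskip
\noindent{\sl Cycles in finite graphs.} Let $U$ run through the normal subgroups of
finite index in $\Gamma$. Put $Y_U=T/U$ and $\wh T=\varprojlim Y_U$. The group
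$\wh\Gamma$ acts on all these graphs. The natural surjection $U\to H_1(Y_U;\Z)$
extends to a homomorphism
\[ c_U:\ol U\to H_1(Y_U;\hZ),\qquad\hbox{with } c_U(xgx^{-1})=x\,c_U(g). \]
If a finite path in $\wh T$ joins a vertex $w$ to $gw$, with $g\in\ol U$, then its
image in $Y_U$ represents $c_U(g)$. To see this, project the path to $Y_{U'}$ and
lift it to $T$, where it joins some $\tilde w$ to $\gamma\tilde w$ with $\gamma\in
g\ol{U'}$, and let $U'$ decrease.

We have $\varprojlim H_1(U;\Z/p)=0$ for every prime $p$, and hence $\varprojlim
H_1(Y_U;\Z/p)=0$. Thus $\wh T$ is a profinite tree. It has no circuits, and the
intersection of two closed connected subgraphs is connected or empty
\cite[chapter 2]{Ribes}. Here connected means that all finite quotients are
connected. Call the set of points joined to a given vertex by finite paths a {\sl
piece} of $\wh T$. Each piece is an ordinary tree. By (b) the edges of $T$ remain
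distinct in $\wh T$, so $T$ embeds in a piece. The stabiliser of $e$ in $\wh\Gamma$
is $\ol{C_e}$.

Suppose that $g=x\gamma x^{-1}$ with $\gamma\in\Gamma$ and $\ell(\gamma)>0$, and
let $L_\gamma\subset T$ be the axis of $\gamma$. Let $A(g)$ be the closure of
$xL_\gamma$ in $\wh T$, and $A_U(g)$ its image in $Y_U$. The set $A(g)$ is the union
of the lines $yL_\gamma$ with $y=x\gamma^\lambda$ and $\lambda\in\hZ$. For each of
these $g=y\gamma y^{-1}$, and $g$ translates the line by $\ell(g)$.

For all sufficiently small $U$ the following holds.
\begin{itemize}
\item[$(*)$] If $g^m\in\ol U$, with $m\ge1$, then $c_U(g^m)$ is an integral cycle
with support $A_U(g)$, and the absolute values of its coefficients have sum
$m\ell(g)$.
\end{itemize}
It is enough to check that the image of $L_\gamma$ crosses no edge of $Y_U$ in both
directions. Let $e$ and $e'$ be edges in a fundamental segment of $L_\gamma$,
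directed along it, and suppose that $\delta\in\Gamma$ takes $e$ to the reverse of
$e'$. Then $\delta\notin\langle\gamma\rangle C_e$. By (b) we have $\delta\notin
U\langle\gamma\rangle C_e$ for small $U$, and so no $\gamma^je$ has the same image
as the reverse of $e'$. There are only finitely many pairs $e,e'$, and $(*)$
follows.

Pass to a subgroup and to powers once more, so that $(*)$ holds for $s$ with
$U=\Gamma$ and $m=1$. The signs of the coefficients of $c_\Gamma(s)$ form a cochain
on $Y_\Gamma$, and define a homomorphism $\kappa:\wh\Gamma\to\hZ$ with
$\kappa(s)=\ell(s)$. If $g$ is conjugate into $\Gamma$ then $\kappa(g)$ is an
integer and $\kappa(g)\le\ell(g)$. Hence
\begin{equation}\label{lower}
\ell(s^js_i)\ge j\ell(s)+\kappa(s_i)\qquad\hbox{for } j\ge0.
\end{equation}
Replacing $s_i$ by $s^js_i$ for $i>1$, we may assume that every $\ell(s_i)>0$.

\medskip
\noindent{\sl An invariant piece.} Let $a$ and $b$ be two of the $s_i$. Take $U$
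small enough for $(*)$ to hold for both, and take $m$ with $a^m,b^m\in\ol U$. The
cycle
\[ c_U(a^mb^m)=c_U(a^m)+c_U(b^m) \]
is represented by a closed path in $Y_U$ of length $\ell(a^mb^m)$. Suppose that
$A_U(a)$ and $A_U(b)$ are at distance $d>0$. By $(*)$ the path must use at least
$m\ell(a)+m\ell(b)$ steps inside these two subgraphs, and it needs at least $d$
more to pass between them. So $d\le C$ by (\ref{bound}), independently of $U$.

Choose one integer $C$ for all the pairs, and let $B_i$ be the union of the paths
of length at most $C$ which start in $A(s_i)$. This is the inverse limit of the
corresponding subgraphs of the $Y_U$, so it is closed and connected. By compactness
any two of the $B_i$ meet. Then $(B_1\cup B_2)\cap B_3$ is connected, and so its two
non-empty closed parts $B_1\cap B_3$ and $B_2\cap B_3$ meet. The same applies to any
three. Replacing the family by the subgraphs $B_1\cap B_i$, induction shows that all
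the $B_i$ have a common vertex $w$. Each $s_iw$ is joined to $w$ by a finite path.
The piece $K$ containing $w$ is therefore invariant under all the $s_i$.

Let $g$ be any positive word in the $s_i$ with $\ell(g)>0$. Then $A(g)$ meets $K$.
For let $P$ be the path in $K$ from $w$ to $gw$. The image of $P\cup
gP\cup\cdots\cup g^{m-1}P$ in $Y_U$ carries $c_U(g^m)$, and so contains $A_U(g)$ by
$(*)$. By compactness $A(g)$ meets $g^\lambda P$ for some $\lambda\in\hZ$. Since
$A(g)$ is invariant under $g^\lambda$, it meets $P$. Consequently the axis of $g$ in
the tree $K$ has the form $yL_\gamma$, where $g=y\gamma y^{-1}$ and
$\gamma\in\Gamma$.

Apply this first to $s$. After conjugating all the $s_i$ by one element we may
assume that $s\in\Gamma$ and that its axis in $K$ is $L_s\subset T$. In particular
$T\subset K$.

\medskip
\noindent{\sl Comparison of axes.} Fix $i$ and a vertex $u$ of $L_s$, and put
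$g=s^js_i$ with $j$ large. Distances are now measured in $K$. We have $d(u,gu)\le
j\ell(s)+d(u,s_iu)$. By (\ref{lower}), the distance $(d(u,gu)-\ell(g))/2$ from $u$
to the axis of $g$ is bounded independently of $j$. The same is then true of $gu$,
and so of $s^ju$. Thus the axis $yL_\gamma$ of $g$ shares an arbitrarily long
segment with $L_s$.

A non-trivial element of $\Gamma$ fixes only boundedly many edges of $T$, by (d).
For large $j$ the end edges $e$ and $e'$ of the shared segment therefore have
$C_e\cap C_{e'}=1$. They lie in both $T$ and $yT$. Since $\wh T/\wh\Gamma=T/\Gamma$,
there is $\delta\in\Gamma$ such that $c=\delta y^{-1}$ fixes $e$. As $ce'$ lies in
$T$, it equals $\delta'e'$ for some $\delta'\in\Gamma$. By (b),
\[ \delta'\in\ol{C_e}\,\ol{C_{e'}}\cap\Gamma=C_eC_{e'}, \]
and so $ce'=c_0e'$ with $c_0\in C_e$. Then $c_0^{-1}c$ lies in
$\ol{C_e}\cap\ol{C_{e'}}$, which is trivial by (b). Hence $y\in\Gamma$. It follows
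that $g\in\Gamma$, and so $s_i\in\Gamma$. Theorem 1 is proved.

\section{Integral homology}

The isomorphism $\Theta$ induces an isomorphism $H\otimes\hZ\to H'\otimes\hZ$,
which I also call $\Theta$. To show that it takes $H$ to $H'$ we need an
arithmetical lemma. This is a case of Skolem's local-global principle for
exponential equations, and the use of the modulus $\beta^N-1$ is familiar from that
subject; compare \cite{BBL}.

\begin{lemma} Let $R$ be the ring of $\Sigma$-integers in a number field, where
$\Sigma$ is a finite set of places including the infinite ones. Let $\beta$ be a
unit of $R$ which is not a root of unity. Suppose that a finite sum $\sum
c_j\beta^{\nu_j}$, with $c_j\in R$ and $\nu_j\in\hZ$, vanishes in every finite
quotient of $R$. Then the sum of the terms with $\nu_j\in\Z$ is zero.
\end{lemma}

\pf Collect together the terms whose exponents agree modulo $\Z$. It is enough to
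reach a contradiction when there are $k\ge1$ terms, with $c_j\ne0$ and with the
$\nu_j$ distinct modulo $\Z$. Normalise absolute values by the product formula, and
put $B=\prod_{v\in\Sigma}\max(1,|\beta|_v)$. By Kronecker's theorem $B>1$.

Take positive integers $N$ tending to 0 in $\hZ$, such that $\beta^N$ stays away
from 1 at each infinite place with $|\beta|_v=1$. This is possible because the
powers of any $\beta^M$ are equidistributed on the circle at each such place. At a
finite place with $|\beta|_v=1$, the value $|\beta^N-1|_v$ is bounded below by a
constant times a fixed negative power of $N$. Hence
\[ \prod_{v\in\Sigma}|\beta^N-1|_v\ge cN^{-A}B^N \]
for some positive constants $c$ and $A$.

The residues of the $\nu_j$ modulo $N$ leave a gap of length at least $N/k$. After
a common shift they are represented by integers $n_j$ between 0 and $N(1-1/k)$. The
differences between the $n_j$ tend to infinity, as the $\nu_j$ are distinct modulo
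$\Z$. So $\delta=\sum c_j\beta^{n_j}$ is non-zero for large $N$, since one term
dominates at a place where $|\beta|_v>1$. By hypothesis $\beta^N-1$ divides $\delta$
in $R$. The product above is therefore at most
$\prod_{v\in\Sigma}|\delta|_v=O(B^{N(1-1/k)})$, which is a contradiction.

\medskip
For a Laurent polynomial $P$ let $L(P)\subset H$ be generated by the differences of
its exponents. Call $P$ {\sl cyclotomic} if it is a unit times $z^h-\zeta$, with $h$
primitive and $\zeta$ a root of unity.

\begin{lemma} Let $P$ be an irreducible factor of $D_\rho$ over $\ol\Q$ which does
not divide $E_\rho$. If $P$ is cyclotomic then $\Theta L(P)\subset\mu H'$ for some
$\mu\in\hZ$. Otherwise $\Theta L(P)\subset H'$.
\end{lemma}

\pf Let $X$ be the zero set of $P$ in the torus $\Hom(H,\ol\Q^*)$. Regard $\rho$
also as a representation of $G'$, by means of $\Theta$, and let $D'=\sum
c_{h'}z^{h'}$ be the corresponding polynomial for $G'$. Its constant term is 1.

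Evaluate the Fox matrix of $G$ in $\rho\otimes\alpha$, where $\alpha\in X$. If
$E_\rho(\alpha)\ne0$ then the last block column is a combination of the others, by
the fundamental formula of Fox calculus. As $D_\rho(\alpha)=0$, all the minors of
size $nd$ vanish. Such points are dense in $X$, so these minors vanish for every
$\alpha\in X$.

Choose a ring $R$ as in lemma 3 over which $\rho$ and $\alpha$ are defined, and let
$R_0$ be a finite quotient of $R$. Let $V=R_0^d$, with the action
$\rho\otimes\alpha$, which extends to $\wh G$. The Fox matrix presents the
$R_0$-module $V\otimes_GI_G$, where $I_G$ is the augmentation ideal, and the minors
generate its $d$th Fitting ideal. This module depends only on $\wh G$ and $V$, since
it is dual to the group of crossed homomorphisms into the dual of $V$. The $d$th
Fitting ideal for $G'$ is therefore zero as well. It contains the value of $D'$,
and so
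\begin{equation}\label{van}
\sum c_{h'}\,\alpha(\Theta^{-1}h')=0\quad\hbox{in every finite quotient of }R.
\end{equation}

Suppose that $P=z^h-\zeta$. Let $A$ be the group of continuous characters of
$H\otimes\hZ$ of finite order which kill $h$, and regard it as a subgroup of
$\Hom(H',\ol\Q^*)$. By (\ref{van}), $D'$ vanishes on a coset of $A$. The Zariski
closure of $A$ is thus a proper algebraic subgroup, so $A$ kills some non-zero
$h'\in H'$. By duality $h'=\nu\,\Theta h$ with $\nu\in\hZ$. Now $\Theta h$ belongs
to a basis of $H'\otimes\hZ$. So $\nu$ is a unit times the greatest common divisor
of the coordinates of $h'$, and $\Theta h$ is a unit times an element of $H'$.

Suppose instead that $P$ is not cyclotomic. Choose $\xi\in\Hom(H,\Z)$ which is
injective on the exponents of $P$, and such that for each exponent $h'$ of $D'$ we
have $\xi(\Theta^{-1}h')\in\Z$ only if $\Theta^{-1}h'\in H$. Since $\hZ/\Z$ is
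torsion-free, these conditions exclude only finitely many subgroups of lower rank.

Consider the points of $X$ of the form $\alpha=\zeta\beta^\xi$, where $\zeta$ is a
character of finite order and $\beta\in\ol\Q^*$. They are Zariski dense in $X$.
Indeed $X$ maps onto the quotient of the torus by the one-parameter subgroup
$\beta^\xi$, this quotient has the same dimension as $X$, and its torsion points
are dense. Torsion points are not dense in $X$, by Laurent's theorem \cite{Laurent}
that an irreducible subvariety with dense torsion points is a torsion translate of a
subtorus. So the points for which $\beta$ is not a root of unity are still dense.

At each of these points (\ref{van}) and lemma 3 show that the polynomial
\[ P_0=\sum_{h'\in\Theta H}c_{h'}\,z^{\Theta^{-1}h'} \]
vanishes. Hence $P$ divides $P_0$. Now $P_0$ has constant term 1, and its exponents
lie in the subgroup $L_0=H\cap\Theta^{-1}H'$. The Newton polytope of $P$ is a
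summand of that of $P_0$, so $L(P)$ lies in the rational span of $L_0$. Finally
$H/L_0$ is torsion-free, because $\hZ/\Z$ is, and so $L(P)\subset L_0$.

\begin{theorem} If $\varphi$ is irreducible and atoroidal then $\Theta H=H'$.
\end{theorem}

\pf We show first that $\Theta=\mu M$, where $\mu$ is a unit of $\hZ$ and $M:H\to
H'$ is an isomorphism. This is clear if $H$ has rank 1, so assume that the rank is
greater.

Let $g$ be essential, with $h=[g]$ not a multiple of $[t]$. By (c) there is a
finite quotient separating the class of $g$ from the other essential classes of the
same degree. Characters span the class functions of a finite group, so for some
$\rho$ the coefficient of $z^h$ in (\ref{log}) is non-zero. The series $\ln E_\rho$
does not contribute to it. Write $D_\rho$ as a product of irreducible factors $P$,
each with constant term 1 and with its other terms of positive degree. The exponents
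of $\ln P$ lie in $L(P)$. Thus $h\in L(P)$ for some factor $P$, which cannot divide
$E_\rho$. By lemma 4, $\Theta h$ is a $\hZ$-multiple of an element of $H'$.

The image in $H$ of the semigroup of lemma 2 generates $H$, and so is Zariski dense
in $H\otimes\Q$. Choose in it a rational basis $h_1,\ldots,h_b$ such that no $h_i$
or $h_i+h_j$ is a multiple of $[t]$. Then $\Theta h_i=\mu_ih_i'$, with
$\mu_i\in\hZ$ and with the $h_i'\in H'$ linearly independent. The sum
$\mu_ih_i'+\mu_jh_j'$ is also a $\hZ$-multiple of an element of $H'$, so $\mu_i$ and
$\mu_j$ are linearly dependent over $\Q$. The matrix entries of $\Theta$ therefore
generate a cyclic group, and $\Theta=\mu M$ with $M$ integral. Both $\mu$ and $\det
M$ are units, since $\Theta$ is invertible.

Hadari \cite{Hadari} has shown that a fully irreducible automorphism preserves a
subgroup $F_1\subset F$ of finite index on whose first homology it has an
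eigenvalue off the unit circle. Let $\rho$ be the permutation representation of $G$
on the cosets of $F_1\rtimes\langle t\rangle$. By (\ref{lef}) and Shapiro's lemma,
the polynomial in one variable obtained from $D_\rho$ by putting
$z^h=z^{\chi(h)}$ has a root off the unit circle. So $D_\rho$ has a factor which is
not cyclotomic, and lemma 4 gives a non-zero $h$ with $\mu Mh\in H'$. Then $\mu$ is
an integer and a unit of $\hZ$, so $\mu=\pm1$. Theorem 2 is proved.

\section{Determination from the finite quotients}

\begin{theorem} Let $G$ be the mapping torus of an irreducible atoroidal
automorphism of a non-trivial finitely generated free group, and let $G'$ be any
free-by-cyclic group. Every isomorphism $\Theta:\wh G\to\wh{G'}$ carries $G$ onto a
conjugate of $G'$. In particular, if $G$ and $G'$ have the same finite quotients
then they are isomorphic.
\end{theorem}

\pf Among free-by-cyclic groups hyperbolicity is determined by the completion
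\cite{HK}, so $G'$ is hyperbolic. Mutanguha \cite{Mutanguha} has proved that having
irreducible atoroidal monodromy is a commensurability invariant of mapping tori.
Hence it holds for every free-by-cyclic decomposition of every subgroup of finite
index in $G$. By theorem 2, $\Theta$ identifies the integral first cohomology of any
two corresponding subgroups of finite index in $G$ and $G'$. These identifications
commute with restriction.

Call a non-zero rational class {\sl fibred} if its kernel is finitely generated. In
a free-by-cyclic group such a kernel is finitely presented \cite{FH}, and hence free
\cite{Bieri}. Being fibred is an open condition \cite{BNS}. By (a) and
\cite{Agol0}, $G'$ has a subgroup $G_0'$ of finite index which is residually finite
rationally solvable. Its $\ell^2$-Betti numbers vanish, as it is a mapping torus.
Kielak's theorem \cite[theorem 5.2]{Kielak} then provides a subgroup $G_1'$ of
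finite index in $G_0'$, and an open subset of $H^1(G_1';\R)$ whose non-zero rational
points are fibred and whose closure contains the restriction of $H^1(G_0';\R)$.

Let $G_1\subset G$ correspond to $G_1'$. The restriction of $\chi$ to $G_1$ is
fibred, and it corresponds to a class in that closure. A nearby rational class is
therefore fibred for both groups. Scaling it gives surjections $\chi_1:G_1\to\Z$ and
$\chi_1':G_1'\to\Z$, with finitely generated free kernels $F_1$ and $F_1'$, such
that $\chi_1'\Theta=\chi_1$.

Apply lemma 2 to this decomposition of $G_1$, and choose finitely many elements of
$S$ which generate $G_1$. By lemma 1, the image under $\Theta$ of every positive
word in them is conjugate into $G_1'$. By theorem 1 we can compose $\Theta$ with an
inner automorphism of $\wh{G_1'}$ so that $\Theta(G_1)\subset G_1'$. Then
$\Theta(G)\subset G'$ by (\ref{root}).

The subgroup $\Theta(F_1)$ of $F_1'$ is finitely generated and dense in
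$\wh{F_1'}$. By M.~Hall's theorem that finitely generated subgroups of free groups
are separable, it is the whole of $F_1'$. Hence $\Theta(G_1)=G_1'$. So $\Theta(G)$
has finite index in $G'$, and being dense it equals $G'$. Theorem 3 is proved.

\begin{corollary} Let $\varphi\in\Out(F)$ be irreducible and atoroidal. If
$\psi\in\Out(F)$ is conjugate to $\varphi$ in every finite quotient of $\Out(F)$,
then it is conjugate to $\varphi$ in $\Out(F)$.
\end{corollary}

\pf Let $F(m)$ be the intersection of the subgroups of index at most $m$ in $F$.
Then $\varphi$ and $\psi$ are conjugate in each $\Out(F/F(m))$, and by compactness
in $\Out(\wh F)$. This gives an isomorphism between the completions of their mapping
tori which preserves degree. Inner automorphisms preserve degree too, so theorem 3
gives an isomorphism of the mapping tori which preserves degree. Its restriction to
$F$ conjugates $\varphi$ to $\psi$.

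\medskip
Theorem 1 makes no reference to a fibration, and lemma 1 holds for every atoroidal
automorphism. When $\varphi$ is reducible one would expect each exponentially
growing stratum of a relative train track to supply a semigroup as in lemma 2, but
this will in general generate only a proper subgroup. The different strata could
then need different conjugating elements. Indeed if $G$ splits over a cyclic group
there are Dehn twists of $\wh G$ with exponents in $\hZ$, so the first assertion of
theorem 3 should not be expected to persist. It seems reasonable to hope that these
twists are the only obstacle, and that all hyperbolic free-by-cyclic groups are
distinguished from one another by their finite quotients. I have not proved this.

\end{document}
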